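\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Br}{\textup{Br}}
\newcommand{\codim}{\textup{codim}}
\newcommand{\Xb}{\overline{X}}

\begin{document}

\title[Arithmetic purity for cubics]{Arithmetic purity of strong approximation for affine cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

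\begin{abstract}
Let $X$ be the complement of a smooth hyperplane section in a smooth cubic hypersurface over a number field, and suppose that this section has a rational point. If $X$ is given by an equation in at least six variables, or by a general equation in five variables, we prove that there is a finite set $S$ of places such that $X$, and every open subset of $X$ with complement of codimension at least two, satisfies strong approximation off $S$. The proof sweeps out $X$ by affine quadrics lying in the tangent hyperplanes at infinity, and by their images under secant involutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most affine varieties known to satisfy strong approximation come from algebraic groups: they are homogeneous spaces, partial compactifications of these, or total spaces of families of them. Min\v{c}hev showed that a variety with this property is geometrically simply connected. Removing a closed subset of codimension two does not change the fundamental group, and Wittenberg asked whether it preserves strong approximation as well.

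\begin{ques}[{\cite[Question 2.11]{Wit}}]\label{ques}
Let $X$ be a smooth variety over a number field which satisfies strong approximation off a finite set $S$ of places. Does the same hold for $X\setminus Z$ whenever $Z$ is closed of codimension at least two?
\end{ques}

Cao, Liang and Xu \cite{CLX} named this property \emph{arithmetic purity}. They proved it for quasi-split semi-simple simply connected groups, and they reduced the case of homogeneous spaces to that of groups. Cao and Huang \cite{CH} treated isotropic groups, spin groups and affine quadrics; see also Cao, Huang and Zhang \cite{CHZ}. On the projective side, C.~Zhang proved purity for complete intersections of large dimension \cite{Zh1}, and deduced it from weak approximation for smooth projective cubic hypersurfaces \cite{Zh2}.

After affine quadrics, the next case is that of affine cubics. These are not homogeneous, and in few variables strong approximation itself is the problem. The circle method gives integral solutions of a locally soluble cubic equation over $\Q$ with non-singular cubic part in ten or more variables \cite{BHB}. For cubic surfaces, Zariski density and the Hilbert property of integral points are known after enlarging the ground field \cite{Beu,HT,Coc}. In this paper we prove strong approximation and its purity together, from five variables on, away from a finite set of places.

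Let $k$ be a number field and let $f\in k[x_1,\dots,x_m]$ have degree $3$. Let $X\subset\Aff^m$ be the hypersurface $f=0$, let $\Xb\subset\PP^m$ be its projective closure, and let $D\subset\PP^{m-1}$ be the hypersurface defined by the cubic part of $f$.

\begin{thm}[Theorems \ref{five} and \ref{six}]\label{main}
Suppose that $m\geq5$, that $\Xb$ and $D$ are smooth, and that $D(k)\neq\emptyset$. If $m=5$, suppose also that the Hessian matrix of $f$ has rank at least $3$ at every point of $X(\bar k)$.

Then there are a finite set $S$ of places containing the archimedean ones, and non-empty open sets $W_v^0\subset X(k_v)$ for the finite $v\in S$, with the following property. For every open $U\subset X$ with $\codim(X\setminus U,X)\geq2$, the closure of $U(k)$ in $U(\A_k^{\infty_k})$ contains every point $(x_v)$ such that $x_v\in W_v^0$ for all finite $v\in S$. In particular, every such $U$ satisfies strong approximation off $S$.
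\end{thm}

The set $S$ does not depend on $U$, and the denominators at the places of $S$ stay bounded. The extra condition for $m=5$ holds for any non-singular cubic part and general terms of lower degree (Example \ref{generic}). It is not needed for the following consequence.

\begin{cor}[Corollary \ref{thin}]
Suppose that $m\geq5$, that $\Xb$ and $D$ are smooth, and that $D(k)\neq\emptyset$. For some integer $N\geq1$, the solutions of $f=0$ in $N^{-1}\OO_k^m$ do not form a thin subset of $X(k)$.
\end{cor}

Theorem \ref{main} is an integral counterpart of Swinnerton-Dyer's theorem \cite{SD} that a smooth cubic surface with a rational point satisfies weak approximation away from finitely many places. It has the same limitation: at the places of $S$ we reach only an open set of local points, so we do not obtain the integral Hasse principle. We remove this limitation only for $m\geq24$ (Corollary \ref{large}). The method does not apply to $m=4$, and it does not decide Question \ref{ques} in general.

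Here is the idea. The tangent hyperplane to $\Xb$ at a point $y\in D$ cuts $X$ in a hypersurface of the form $wq(z)+c(z)=0$ with $q$ quadratic. The level sets of $q$ on this hypersurface are affine quadrics in $m-2$ variables, to which \cite{CLX} and \cite{CH} apply (\S\ref{pencil}). We then choose $y\in D(k)$ so that its tangent hyperplane passes close to the given local points (\S\S\ref{infinity}--\ref{secfive}). A local point at which the Hessian is very degenerate may lie on no such hyperplane. At the cost of one variable, we move these points by the secant involution attached to a second point of $D$ (\S\ref{secsix}).

Several ingredients are classical. Making a cubic equation linear along a rational zero of its cubic part underlies the old identities for sums of cubes \cite{Mor}, and Watson \cite{Wat} solved cubic equations by reducing them to quadratic ones. The fibration argument of \S\ref{pencil}, including the use of an auxiliary place against the Brauer group of a fibre, follows Colliot-Th\'el\`ene and Xu \cite{CTX13} and Colliot-Th\'el\`ene and Harari \cite{CTH}. The use of the secant law in \S\ref{wwa} is Swinnerton-Dyer's \cite{SD}.

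\section{Notation and terminology}

We write $\Omega_k$ for the set of places of $k$ and $\infty_k$ for the set of archimedean places. For a finite place $v$, we write $\OO_v$ for the ring of integers of $k_v$, $\F_v$ for its residue field, and $N_v=|\F_v|$. A bar over a point denotes its reduction. The ring of ad\`eles without $S$-components is $\A_k^S$.

\begin{defn}
A smooth $k$-variety $V$ satisfies \emph{strong approximation off $S$} if $V(k)$ is dense in the image of $V(\A_k)$ in $V(\A_k^S)$. It satisfies \emph{arithmetic purity off $S$} if every open subset with complement of codimension at least $2$ satisfies strong approximation off $S$.
\end{defn}

Let $U=V\setminus Z$, with $Z\subset V$ closed in an affine space. We write $\cU(\OO_v)$ for the set of points of $V(k_v)$ with integral coordinates whose reduction is not in the reduction of $Z$. A \emph{basic open set} of $U(\A_k^{\infty_k})$ is a product $W=\prod_{v\notin\infty_k}W_v$ of non-empty open sets such that $W_v=\cU(\OO_v)$ for all $v$ outside a finite set $T\supset\infty_k$. We may always enlarge $T$.

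We use the Lang--Weil estimates in their uniform form. An $\F_v$-variety of dimension $r$ and bounded degree, in a space of fixed dimension, has $O(N_v^r)$ points. If it is geometrically integral, it has $N_v^r+O(N_v^{r-1/2})$ smooth points. We also use Hensel's lemma and the implicit function theorem. In particular, every neighbourhood of a smooth $k_v$-point of an irreducible variety is Zariski dense.

The following is our main arithmetic input.

\begin{thm}[Cao--Liang--Xu, Cao--Huang]\label{quadric}
Let $Q$ be a non-degenerate quadratic form over $k$ in $n\geq3$ variables, isotropic at some archimedean place. Let $a\in k^\times$, let $Y$ be the affine quadric $Q(z)=a$, and let $Z\subset Y$ be closed of codimension at least $2$. If a point of $(Y\setminus Z)(\A_k)$ is orthogonal to $\Br(Y)$, then its image in $(Y\setminus Z)(\A_k^{\infty_k})$ lies in the closure of $(Y\setminus Z)(k)$.
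\end{thm}

Indeed, $Y(k)\neq\emptyset$ by the Hasse--Minkowski theorem. The variety $Y$ is homogeneous under $\textup{Spin}(Q)$ with connected stabilizers, and $\bar k[Y]^\times=\bar k^\times$. The group $\textup{Spin}(Q)$ satisfies arithmetic purity off $\infty_k$ by \cite[Theorem 1.6(i)]{CH}. So \cite[Theorem 1.3]{CLX} applies.

The Brauer group of $Y$ is computed in \cite[\S5]{CTX09}, over $k$ or any completion where $Y$ has a point. For $n\geq4$ it consists of constant classes. If $n=3$ and $-a\det Q$ is not a square, then modulo constants it has order $2$ and is generated by the quaternion algebra
\begin{equation}\label{alpha}
(\lambda,\,-a\det Q).
\end{equation}
Here $\lambda=0$ is the tangent plane at any rational point of the projective closure of $Y$.

\section{Arithmetic purity for a pencil of affine quadrics}\label{pencil}

Let $n\geq3$, and let $q,c\in k[z_1,\dots,z_n]$ have degrees $2$ and $3$. Let $Q$ be the quadratic part of $q$. Let $\overline C\subset\PP^n$ be defined by the homogenizations of $q$ and $c$, let $C^\infty$ be its section by the hyperplane at infinity, and put $C=\overline C\setminus C^\infty$.

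We call the pair $(q,c)$ \emph{regular} if $Q$ is non-degenerate and $\overline C$, $C^\infty$ are smooth of dimensions $n-2$, $n-3$. In that case $C$ is geometrically integral, and $dq$, $dc$ are independent along $C$. Hence
\[
V:\quad wq(z)+c(z)=0
\]
is a smooth geometrically integral hypersurface of dimension $n$ in $\Aff^{n+1}$.

\begin{prop}\label{fibre}
If $(q,c)$ is regular and $Q$ is isotropic at some archimedean place, then $V$ satisfies arithmetic purity off $\infty_k$.
\end{prop}

\begin{proof}
After a translation we have $q=Q-\kappa$ with $\kappa\in k$. For $d\neq0$, projection to the coordinates $z$ identifies the fibre $Y_d=V\cap\{q=d\}$ with the quadric $Q(z)=\kappa+d$.

Let $U=V\setminus Z$ with $\dim Z\leq n-2$, and let $W$ be a basic open set. Enlarge $T$ so that for $v\notin T$ the place $v$ is odd, the pair $(q,c)$ is integral and regular modulo $v$, and $\kappa$ is zero or a unit. The reduction of $Z$ has $O(N_v^{n-2})$ points.

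\emph{Step 1.} If $T$ is large enough, then $Y_d(k_v)\cap W_v\neq\emptyset$ for all $v\notin T$ and all non-zero $d\in\OO_v$.

If $d$ is a unit, the reduction of $Y_d$ has $(1+o(1))N_v^{n-1}$ smooth points, uniformly in $d$. One of them is outside $Z$, and it lifts. If $d$ is not a unit, take a point $(\bar z,\bar w)\in C(\F_v)\times\F_v$ outside $Z$. It exists because $C\times\Aff^1$ is geometrically integral of dimension $n-1$. Lift $\bar w$ to $w\in\OO_v$, and solve $q(z)=d$, $c(z)=-wd$ by Hensel's lemma.

\emph{Step 2.} Suppose that $n=3$. If $T$ is large enough, $v\notin T$ and $v(\kappa+d)=1$, then the class \eqref{alpha} takes two values on $Y_d(k_v)\cap W_v$.

Let $e\in\OO_v^3$ be a primitive isotropic vector, and let $B$ be the bilinear form of $Q$. Up to a constant class, we may compute \eqref{alpha} over $k_v$ with $\lambda(z)=B(z,e)$. Where $\lambda(z)$ is a unit, the Hilbert symbol is the quadratic character of $\lambda(\bar z)$.

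If $\kappa\neq0$, then $d$ is a unit. By Step 1, all but $O(N_v)$ points $\bar z$ of the cone $Q=0$ come from $Y_d(k_v)\cap W_v$. The function $\lambda$ is a non-zero square at $N_v(N_v-1)/2$ points of the cone, and a non-square at as many.

If $\kappa=0$, then by Step 1 all but $O(1)$ points $\bar z\in C(\F_v)$ come from $Y_d(k_v)\cap W_v$. The curve $\overline C$ meets the plane at infinity transversally in six points of the conic $Q=0$, and $B(\cdot,e)$ vanishes at only one point of this conic. So $\lambda$ has a simple pole on $\overline C$ modulo $v$. By Weil's bound, it takes both non-zero square and non-square values on the available points once $N_v$ is large.

\emph{Step 3.} For each finite $v\in T$, choose $x_v\in W_v$ at which $q:V\to\Aff^1$ is smooth and non-zero. Consider the $d\in k$ which are integral outside $T$ and so close to $q(x_v)$ that $Y_d(k_v)$ meets $W_v$, for each finite $v\in T$. If $n=3$, fix $v_1\notin T$ and require also $v_1(\kappa+d)=1$.

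These $d$ contain a coset of a lattice in $k\otimes_\Q\R$. So infinitely many of them give $\kappa+d$ the sign of $Q$ at every real place where $Q$ is definite. Among those, choose one with $d(\kappa+d)\neq0$ and $\dim(Z\cap Y_d)\leq n-3$; this excludes only finitely many values.

By Step 1, $Y_d\setminus Z$ has an adelic point whose finite part lies in $W$. If $n=3$, Step 2 lets us change it at $v_1$ to make it orthogonal to $\Br(Y_d)$. If $n\geq4$, it is orthogonal already. Theorem \ref{quadric} gives a point of $U(k)$ in $W$.
\end{proof}

\section{Tangent hyperplanes at infinity}\label{infinity}

From now on $m\geq5$, the varieties $\Xb$ and $D$ are smooth, and $D(k)\neq\emptyset$. Let $G$ and $f_2$ be the cubic and quadratic parts of $f$, and let $F(x_0,\dots,x_m)$ be its homogenization. For $x=(x_0:\dots:x_m)$, define a quadratic form in $y=(y_1,\dots,y_m)$ by
\[
P_x(y)=x_0f_2(y)+\sum_{i=1}^m x_i\frac{\partial G}{\partial y_i}(y).
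\]
On $\Aff^m$ we take $x_0=1$. There $P_x$ is half the Hessian form of $f$ at $x$, and
\begin{equation}\label{taylor}
f(x+ty)=f(x)+t\,\nabla f(x)\cdot y+t^2P_x(y)+t^3G(y).
\end{equation}
Put
\[
D_x=\{y\in D: P_x(y)=0\},\qquad \Sigma_r=\{x\in\Xb:\operatorname{rank}P_x\leq r\}.
\]

Let $y\in D$. The tangent hyperplane $T_y\Xb$ has equation $P_x(y)=0$. Let $\Pi_y\subset\Aff^m$ be its affine part, and put $V_y=X\cap\Pi_y$. The hyperplane $\Pi_y$ is stable under translation by $y$. Write its points as $z+wy$, with $z$ in a transversal affine subspace of dimension $m-2$. By \eqref{taylor},
\[
V_y:\quad wq_y(z)+c_y(z)=0,\qquad q_y(z)=\nabla f(z)\cdot y,\quad c_y(z)=f(z).
\]

In the notation of \S\ref{pencil}, $Q_y$ is the second fundamental form of $D$ at $y$. The schemes $\overline C_y$ and $C_y^\infty$ parametrize the lines through $y$ in $\Xb$ and in $D$. We also put
\[
R_y=\{x\in V_y:\nabla f(x)\cdot y=0\}\cong C_y\times\Aff^1,\qquad K_y=D\cap T_yD.
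\]
The cubic $K_y$ has equation $wQ_y(z)+G(z)=0$.

For distinct points $p,p'\in\Xb$ spanning a line not contained in $\Xb$, let $p*p'$ be the third point of $\Xb$ on that line. For $y\in D$, the map
\[
\iota_y(x)=x*y=x-\frac{\nabla F(x)\cdot y}{P_x(y)}\,y
\]
is a regular involution of $\Xb\setminus T_y\Xb$. It preserves $X\setminus\Pi_y$ and $D\setminus T_yD$.

\begin{lem}\label{basic}
\textup{(1)} Over an algebraic closure, the homogeneous coordinate rings of $\Xb$ and $D$ are factorial. In particular, all $V_y$ and $K_y$ are geometrically integral, and so is $D_x$ when $P_x$ has rank at least $3$.

\textup{(2)} If $m\geq6$, every affine subspace of codimension $2$ in $\Aff^m$ cuts $X$ in a geometrically integral variety of dimension $m-3$.

\textup{(3)} We have $\dim\Sigma_2\leq1$ and $\dim\Sigma_4\leq3$.

The same statements hold modulo almost all places.
\end{lem}

\begin{proof}
(1) Factoriality is the Grothendieck--Lefschetz theorem, since both dimensions are at least $3$. In degrees $\leq2$ these rings agree with the polynomial ring. So linear forms, and quadratic forms of rank at least $3$, remain irreducible in them and are therefore prime.

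(2) The Gauss map of a smooth cubic hypersurface is finite. Hence a linear section of $\Xb$ of codimension $2$ has singular locus of dimension at most $1$. It is a cubic hypersurface of dimension $m-3\geq3$, so it is geometrically integral.

(3) For $x\in D$, the vector $x$ is a non-singular zero of $P_x$, and $Q_x$ is the form induced on $x^\perp/\langle x\rangle$. So $\operatorname{rank}P_x=\operatorname{rank}Q_x+2$. The differential of the Gauss map of $D$ at $x$ has the rank of $Q_x$. As this map is finite, generic smoothness gives $\dim(\Sigma_r\cap D)\leq r-2$. Since $D$ is a hyperplane section, $\dim\Sigma_r\leq r-1$.

The proofs of (1) and (2) apply at all places of good reduction not dividing $6$, and (3) spreads out.
\end{proof}

\begin{lem}\label{general}
There is a dense open subset $D^\circ\subset D$ such that, for $y\in D^\circ$:

\textup{(1)} the pair $(q_y,c_y)$ is regular;

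\textup{(2)} the Gauss map $\gamma$ of $D$ is an isomorphism above a neighbourhood of $\gamma(y)$ in $\gamma(D)$, and $y$ is the only singular point of $K_y$;

\textup{(3)} if $m\geq6$, every quadric of rank at least $3$ in $T_yD$ cuts $K_y$ in a geometrically integral variety.

Moreover, if $Z\subset X$ is closed of codimension at least $2$, then $\dim(Z\cap V_y)\leq m-4$ for general $y\in D$.
\end{lem}

\begin{proof}
The Gauss map is finite, hence birational onto its image by biduality. This gives (2), and the non-degeneracy of $Q_y$, for general $y$.

In characteristic $0$, non-free lines do not cover a smooth projective variety \cite[II.3.11]{Kol96}. So the lines of $D$ through a general $y$ are free in $D$. They are then free in $\Xb$, because $D$ has normal bundle $\OO(1)$. An irreducible family of non-free lines of $\Xb$ not contained in $D$ sweeps out an irreducible variety of dimension at most $m-2$. This variety is not contained in $D$, so it misses a general $y\in D$.

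Thus all lines through a general $y$ are free. It follows that $\overline C_y$ and $C_y^\infty$ are smooth of the expected dimensions $m-4$ and $m-5$. This proves (1).

For (3), work over an algebraic closure. As $m\geq6$, the complete intersection $C_y^\infty$ is integral. So $Q_y$ is a prime element of the homogeneous coordinate ring of $K_y$. Inverting it gives a localization of a polynomial ring. By Nagata's criterion the ring is factorial, and we conclude as in Lemma \ref{basic}(1).

Finally, a component of $Z$ of dimension $m-3\geq2$ contains a point $x$ with $P_x\neq0$, by Lemma \ref{basic}(3). This point is not in $\Pi_y$ for general $y$.
\end{proof}

Properties (1) and (2) spread out, and (3) follows from (1) over any field. So all three hold for the points of $D^\circ$ modulo almost all places.

\begin{lem}\label{real}
Let $v$ be a real place and $y\in D^\circ(k_v)$. There is a real line tangent to $D$ at $y$ whose third point of intersection with $D$ is different from $y$ and is a point where the second fundamental form of $K_y$ is indefinite.
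\end{lem}

\begin{proof}
We first show that this form vanishes at only finitely many smooth points of $K_y$. If it vanished along a curve, the tangent hyperplane $\ell=0$ of $K_y$ would be constant along that curve. It would cut $K_y$ in a cubic with triple points along the curve, hence along a line $L$. The equation of $K_y$ would be $\ell Q_1+c_1$, with $c_1$ vanishing to order $3$ along $L$. At a zero of $Q_1$ on $L$, the cubic $K_y$ would have a singular point with quadratic part of rank at most $2$. But its only singular point has rank $m-2\geq3$.

Now choose a real two-dimensional space of vectors $z$ on which $Q_y$ is definite. The third points of the corresponding tangent lines form a loop
\[
\PP^1(\R)\to K_y(\R)\setminus\{y\},\qquad z\mapsto Q_y(z)z-G(z)y.
\]
For a general such space, the loop avoids the finitely many points above. It is given by forms of odd degree, so the normal bundle $\OO(3)$ of $K_y$ pulls back to the non-trivial real line bundle on the circle. If the second fundamental form were semi-definite all along the loop, its trace with respect to a Riemannian metric would be a nowhere vanishing section of that bundle. This is impossible.
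\end{proof}

\section{Approximation by rational points at infinity}\label{wwa}

For surfaces, part (1) of the next proposition is Swinnerton-Dyer's theorem \cite{SD}. We give a proof in the form that we need.

\begin{prop}\label{delta}
There are a finite set $S\supset\infty_k$ and non-empty open sets $\Delta_v\subset D(k_v)$, with $\Delta_v=D(k_v)$ for $v\notin S$, such that:

\textup{(1)} the closure of $D(k)$ in $\prod_{v\in\Omega_k}D(k_v)$ contains $\prod_v\Delta_v$;

\textup{(2)} for each archimedean $v$, the form $Q_y$ is isotropic for some $y\in\Delta_v\cap D^\circ(k_v)$.
\end{prop}

\begin{proof}
\emph{Step 1.} By \cite{Kol02}, there is a smooth morphism $\psi_0:E\to D$ from a non-empty open subset $E$ of an affine space. Put $\psi(a,b)=\psi_0(a)*\psi_0(b)$, on the open subset of $E\times E$ where the three points are distinct. We claim that the generic fibre of $\psi$ is geometrically integral.

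Work over $\bar k$. Let $L$ be the Galois closure of the algebraic closure of $\bar k(D)$ in $\bar k(E)$, and let $B\subset D$ be its branch divisor. Fix a point $p$ on each component of $B$. For general $y\in D$, each such $p$ lies outside $T_yD$, and $\iota_y(p)=\iota_p(y)$ lies outside $B$. Then $\iota_y^*L$ is unramified along $B$, so $L\cap\iota_y^*L$ is unramified in codimension one. As $D$ is smooth and simply connected, this intersection is $\bar k(D)$.

Hence $L$ and $\iota_y^*L$ are linearly disjoint. So the smooth variety $\{(a,b):\psi_0(b)=\iota_y(\psi_0(a))\}$ is irreducible. It contains $\psi^{-1}(y)$ as a dense open subset, which proves the claim.

\emph{Step 2.} After shrinking its source, $\psi$ is smooth with geometrically integral fibres over a dense open subset $D_1\subset D$. By Lang--Weil and Hensel's lemma, for $v$ outside a finite set $S$, every point of $D(k_v)$ which reduces into $D_1$ is the image of a $k_v$-point under $\psi$.

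Let $y\in D(k_v)$. Consider the points $\bar p$ of $D_1$ modulo $v$ such that $\bar p\notin T_{\bar y}D$, $\iota_{\bar y}(\bar p)\in D_1$ and $\iota_{\bar y}(\bar p)\neq\bar p$. They form a non-empty open set whose complement has bounded degree. After enlarging $S$, independently of $y$, this set has an $\F_v$-point. For a lift $p$ we have $y=p*\iota_y(p)$, and both factors are in the image of $\psi$.

So the rational map $\varphi(s,t)=\psi(s)*\psi(t)$ is surjective on $k_v$-points for $v\notin S$. For $v\in S$, let $\Delta_v$ be the image of the $k_v$-points where $\varphi$ is smooth. Weak approximation for affine space gives (1).

\emph{Step 3.} Part (2) needs proof only for real $v$. The image of $\psi$ contains a neighbourhood of some $p\in D^\circ(k_v)$. Letting secants tend to tangents, we see that the closure of $\Delta_v$ contains the point $y\in K_p$ given by Lemma \ref{real}. The second fundamental form of $K_p$ at $y$ is a restriction of $Q_y$. So $Q_y$ is indefinite, and this persists in a neighbourhood of $y$.
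\end{proof}

We fix such sets $\Delta_v$ and an archimedean place $v_0$. We enlarge $S$, in a way depending only on $X$, so that the statements of \S\ref{infinity} hold modulo every $v\notin S$, and so that $N_v$ is large enough for Lemmas \ref{local1} and \ref{local2}.

\section{Arithmetic purity for cubic hypersurfaces in five variables}\label{secfive}

The arguments of this section apply to every $m\geq5$. Let
\[
I=\{(y,x)\in D\times X:P_x(y)=0\}.
\]
This is a hypersurface in $D\times X$ whose fibres over $D$ are the $V_y$. So it is geometrically irreducible, and it is smooth over $D^\circ$. Its fibres over $X$ are the $D_x$.

We call $x\in X(k_v)$ \emph{visible} if $D_x$ is smooth of dimension $m-3$ at some point $y\in\Delta_v$. This means that $I\to X$ is smooth at $(y,x)$. The visible points form an open set. It is non-empty: $I\to X$ is surjective, and the $k_v$-points of $I$ over $\Delta_v$ are Zariski dense because the $V_y$ with $y\in D^\circ$ are rational.

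\begin{prop}\label{visible}
Let $U=X\setminus Z$ with $\codim(Z,X)\geq2$, and let $(x_v)\in U(\A_k^{\infty_k})$. If every $x_v$ is a limit of visible points, then $(x_v)$ lies in the closure of $U(k)$.
\end{prop}

\begin{proof}
Let $W$ be a basic open set containing $(x_v)$. For $v\notin S$ and any $y\in D(k_v)$, the reduction of $V_y$ is a geometrically integral cubic of dimension $m-2$. The reduction of $Z$ has $O(N_v^{m-3})$ points. So we can take $T\supset S$ so large that
\begin{equation}\label{meets}
V_y(k_v)\cap W_v\neq\emptyset
\end{equation}
for all $v\notin T$ and all $y\in D(k_v)$.

Let $v\in T$ be finite. There is a smooth point $(y,x)\in I(k_v)$ with $y\in\Delta_v$ and $x\in W_v$. After a small perturbation $y\in D^\circ$. As $I$ is smooth over $D^\circ$, condition \eqref{meets} holds for all $y$ in a non-empty open subset of $\Delta_v$.

At $v_0$, take a non-empty open subset of $\Delta_{v_0}\cap D^\circ(k_{v_0})$ on which $Q_y$ is isotropic and $\dim(Z\cap V_y)\leq m-4$. By Proposition \ref{delta}, some $y\in D(k)$ lies in all these open sets. Then $W$ meets $(V_y\setminus Z)(\A_k^{\infty_k})$, and $Z\cap V_y$ has codimension at least $2$ in $V_y$. Proposition \ref{fibre} gives a $k$-point of $V_y\setminus Z$ in $W$.
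\end{proof}

\begin{lem}\label{local1}
Let $v\notin S$ and $x\in X(k_v)$. If the reduction $\bar x\in\Xb(\F_v)$ is not in $\Sigma_2\cap X$, then $x$ is visible.
\end{lem}

\begin{proof}
If $P_{\bar x}$ has rank at least $3$, then $D_{\bar x}$ is geometrically integral by Lemma \ref{basic}(1). Otherwise $\bar x\in D$. In that case $\bar x$ is a non-singular $\F_v$-zero of $P_{\bar x}$, so $P_{\bar x}$ is a product of two independent linear forms over $\F_v$. Then $D_{\bar x}$ is the union of two distinct geometrically integral hyperplane sections. In both cases $D_{\bar x}$ has a smooth $\F_v$-point by Lang--Weil, and this point lifts to $D_x$.
\end{proof}

\begin{thm}\label{five}
Let $m\geq5$. For finite $v\in S$, let $W_v^0$ be the set of visible points. Let $U\subset X$ be open with complement of codimension at least $2$. Then the closure of $U(k)$ in $U(\A_k^{\infty_k})$ contains every $(x_v)$ such that
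\begin{itemize}
\item[-] $x_v\in W_v^0$ for all finite $v\in S$;
\item[-] $x_v$ does not reduce into $\Sigma_2\cap X$ for any $v\notin S$.
\end{itemize}
If $\Sigma_2\cap X=\emptyset$, the conclusion of Theorem \ref{main} holds.
\end{thm}

\begin{proof}
The first statement combines Proposition \ref{visible} and Lemma \ref{local1}. If $\Sigma_2\cap X$ is empty, we may enlarge $S$ so that it is empty modulo every $v\notin S$. Strong approximation off $S$ follows because each $W_v^0$ meets $U(k_v)$.
\end{proof}

\begin{cor}\label{thin}
Let $m\geq5$. For some integer $N\geq1$, the set $X(k)\cap N^{-1}\OO_k^m$ is not thin.
\end{cor}

\begin{proof}
Put $U=X\setminus\Sigma_2$. Its complement has codimension at least $3$ by Lemma \ref{basic}(3). Enlarge $S$ so that $\cU(\OO_v)\neq\emptyset$ for $v\notin S$. Choose $N$ so that $N^{-1}\OO_v^m$ meets $W_v^0$ for all finite $v\in S$. By Theorem \ref{five}, our set contains a dense subset of $\prod_{v\notin S}\cU(\OO_v)$.

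For each finite cover of $U$ of degree at least $2$ by an integral variety, there are infinitely many $v$ such that some residue class in $\cU(\OO_v)$ contains no image of a $k_v$-point \cite[\S\S3.5--3.6]{Ser}. Use a different place for each of finitely many covers, and one more to avoid a proper closed subset. This shows that a thin set cannot be dense in the product.
\end{proof}

\begin{cor}\label{large}
If $m\geq24$, then $X$ satisfies arithmetic purity off $\infty_k$.
\end{cor}

\begin{proof}
Smooth cubic hypersurfaces of dimension at least $15$ satisfy weak approximation \cite{Ski}. So we may take $\Delta_v=D(k_v)$ for all $v$.

Each $V_y$ has finitely many singular points, so the singular locus of $I$ does not dominate $X$. Hence $D_x$ is smooth of dimension $m-3$ for general $x\in X$. For finite $v$ and $x\in X(k_v)$, the form $P_x$ vanishes on a subspace of $k_v^m$ of dimension at least $(m-4)/2\geq10$. The cubic form $G$ has a non-trivial zero on that subspace \cite{Lew}. So the visible points are dense in $X(k_v)$, and Proposition \ref{visible} applies.
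\end{proof}

\section{Arithmetic purity for cubic hypersurfaces in at least six variables}\label{secsix}

In this section $m\geq6$. We replace the varieties $V_y$ by their images $\iota_p(V_y\setminus\Pi_p)$, where $y$ lies on the tangent hyperplane to $D$ at a second point $p$. Let
\[
M=\{(p,y):p\in D^\circ,\ y\in K_p\setminus\{p\}\}.
\]
It is smooth over $D^\circ$ with geometrically integral rational fibres.

For $(p,y)\in M$, the function $x\mapsto P_x(p)$ has linear part $\nabla G(p)\cdot x$. It is invariant under translation by $y$, since $y\in T_pD$. It is non-constant on $\Pi_y$, since $T_pD\neq T_yD$. Therefore the slices
\[
V_{y,e}=\{x\in V_y:P_x(p)=e\}
\]
again have the form $wq(z)+c(z)=0$, now with $n=m-3$ variables $z$. Their quadratic form does not depend on $e$: it is the second fundamental form of $K_p$ at $y$. For $e\neq0$, the involution $\iota_p$ is regular on $V_{y,e}$.

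\begin{lem}\label{slices}
There is a dense open subset $M^\circ\subset M$ such that, for $(p,y)\in M^\circ$, we have $y\in D^\circ$ and $p\notin T_yD$, and the pair defining $V_{y,e}$ is regular for all but finitely many $e$.
\end{lem}

\begin{proof}
Work over $\bar k$, and fix $y\in D^\circ$. The points $p$ with $y\in T_pD$ form the variety $D_y$. It is integral, since $P_y$ has rank $m$. A general $p\in D_y$ lies in $D^\circ$ and not in $T_yD$. Such a point defines a hyperplane $T_pD\cap T_yD$ in the space $\PP^{m-3}$ of tangent directions at $y$. We claim that a general hyperplane arises in this way.

The Gauss map $\gamma$ sends $D_y$ birationally onto a hypersurface in the space $\PP^{m-2}$ of hyperplanes through $y$. As $\gamma$ is given by quadrics, this hypersurface has degree $3\cdot2^{m-2}$. The variety $D_y$ has a double point at $y$, with tangent cone $Q_y=0$. By Lemma \ref{general}(2), $\gamma(y)$ is a double point of $\gamma(D_y)$. Its multiplicity is less than the degree, so projection from $\gamma(y)$ is dominant on $\gamma(D_y)$. This is the claim.

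By Bertini's theorem, for general $p$ the hyperplane is transversal to the quadric $Q_y=0$ and to $C_y^\infty$. These are open conditions on $M$. They give the non-degeneracy of the quadratic form of the slices and the required smoothness at infinity. They also imply that the members of the pencil $P_x(p)=ex_0$ on $\overline C_y$ are smooth along its base locus. So all but finitely many members are smooth.
\end{proof}

Let
\[
J=\{(p,y,x'):(p,y)\in M,\ x'\in V_y\setminus\Pi_p\},\qquad \mathrm{ev}(p,y,x')=\iota_p(x')\in X.
\]
Like $I$, the variety $J$ is geometrically irreducible. It is smooth over $M^\circ$. Let $J^\circ$ be its part over $M^\circ$.

\begin{lem}\label{local2}
For $v\notin S$, the set $\mathrm{ev}(J^\circ(k_v))$ is dense in $X(k_v)$.
\end{lem}

\begin{proof}
It suffices to approximate a point $x\in X(k_v)$ with $P_x\neq0$. Let $\bar x\in\Xb(\F_v)$ be its reduction. The hyperplane $T_{\bar x}\Xb$ does not contain $D$, because $D$ is smooth.

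For $\bar p\in D$ outside this hyperplane, the point $\bar x*\bar p$ is defined and differs from $\bar x$. So $\bar p\mapsto\bar x*\bar p$ is injective there. Now $\Sigma_4$ has $O(N_v^3)$ points, while $D$ has about $N_v^{m-2}\geq N_v^4$ points. Hence we can choose $\bar p\in D^\circ(\F_v)$ such that $\bar x'=\bar x*\bar p$ is not in $\Sigma_4$.

The restriction of $P_{\bar x'}$ to the hyperplane $T_{\bar p}D$ then has rank at least $3$. By Lemma \ref{general}(3) and Lang--Weil, $K_{\bar p}\cap\{P_{\bar x'}=0\}$ has a smooth $\F_v$-point $\bar y$.

Lift $\bar p$ to $p\in D^\circ(k_v)$ with $P_x(p)\neq0$. The point $x'=\iota_p(x)$ lies in $X\setminus\Pi_p$ and reduces to $\bar x'$. Lift $\bar y$ to a smooth point $y$ of $K_p\cap\{P_{x'}=0\}$. Then $(p,y,x')$ is a smooth $k_v$-point of $J$ mapping to $x$, and it is a limit of points of $J^\circ(k_v)$.
\end{proof}

In particular $\mathrm{ev}$ is dominant. For finite $v\in S$, consider the points of $J^\circ(k_v)$ with $p\in\Delta_v$. They are Zariski dense, because $K_p$ and $V_y$ are rational. So their image under $\mathrm{ev}$ contains a non-empty open set, which we now call $W_v^0$.

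\begin{thm}\label{six}
Let $m\geq6$ and let $U=X\setminus Z$ with $\codim(Z,X)\geq2$. The closure of $U(k)$ in $U(\A_k^{\infty_k})$ contains every $(x_v)$ such that $x_v\in W_v^0$ for all finite $v\in S$. In particular, $X$ satisfies arithmetic purity off $S$.
\end{thm}

\begin{proof}
Let $W$ be a basic open set containing such a point. Call $(p,y)\in M(k_v)$ \emph{good at $v$} if some $x'\in(V_y\setminus\Pi_p)(k_v)$ satisfies $\iota_p(x')\in W_v$. We choose $p$, then $y$, then $e$.

\emph{Step 0.} If $T\supset S$ is large enough and $v\notin T$, then $(p,y)$ is good at $v$ whenever $\bar y$ is a smooth point of $K_{\bar p}$.

Indeed, the tangent hyperplanes to $D$ at $\bar p$ and $\bar y$ then differ. So $V_{\bar y}\setminus\Pi_{\bar p}$ has $(1+o(1))N_v^{m-2}$ smooth points. The map $\iota_{\bar p}$ is injective, so it sends only $O(N_v^{m-3})$ of them into $Z$. Any other smooth point lifts to a suitable $x'$.

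\emph{Step 1. Choice of $p$.} For each finite $v\in T$, there is a non-empty open set $M_v\subset M^\circ(k_v)$ of good pairs with $p\in\Delta_v$. This follows from Lemma \ref{local2} if $v\notin S$, and from the definition of $W_v^0$ if $v\in S$.

There is also a non-empty open set $M_{v_0}\subset M^\circ(k_{v_0})$, with $p\in\Delta_{v_0}$, on which the quadratic form of the slices is isotropic. For real $v_0$ this is Lemma \ref{real}.

The projections of these sets to $D(k_v)$ are open. By Proposition \ref{delta} and Lemma \ref{general}, we can choose $p\in D^\circ(k)$ in all of them, with $\dim(Z\cap V_p)\leq m-4$.

Fix coordinates for $p$. The variety $R_p$ is geometrically integral of dimension $m-3$, so it is not contained in $Z$. Choose a finite set $T'\supset T$ such that, modulo each $v\notin T'$:
\begin{itemize}
\item[(a)] the coordinates of $p$ are primitive, and $\bar p$ is the only singular point of $K_{\bar p}$;
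\item[(b)] the functions $f(x)$, $P_x(p)$ and $\nabla f(x)\cdot p$, which define $R_p$, have independent differentials along $R_p$;
\item[(c)] $R_p$ has an $\F_v$-point $u_v$ outside $Z$.
\end{itemize}

\emph{Step 2. Choice of $y$.} The smooth rational variety $K_p\setminus\{p\}$ satisfies weak approximation. Choose a $k$-point $y$ on it such that $(p,y)\in M_v$ for $v=v_0$ and for all finite $v\in T$, and such that $\bar y$ is a smooth point of $K_{\bar p}$ for $v\in T'\setminus T$. The last condition can be met because $K_{\bar p}$ is geometrically integral.

For $x\notin\Pi_p$, the form $P_x$ does not vanish at $p$, so it does not vanish identically on $K_p$. Taking $y$ general, we may therefore assume that
\[
Z'=V_y\cap\iota_p(Z\setminus\Pi_p)
\]
has dimension at most $m-4$.

We claim that $(p,y)$ is good at every finite place. By Step 0 and (a), only the places $v\notin T'$ with $\bar y=\bar p$ remain. At such a place, the equations
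\[
f(x)=P_x(y)=\nabla f(x)\cdot p=0
\]
reduce to those of $R_p$. By (b), the lifts of $u_v$ satisfying them form a $v$-adic manifold of dimension $m-3$. Those with $P_x(p)=0$ lie in $R_p\cap\Pi_y$. This variety has dimension $m-4$, since $p\notin T_yD$. So some lift $x'$ is outside $\Pi_p$. It satisfies $\iota_p(x')=x'\in\cU(\OO_v)$, which proves the claim.

\emph{Step 3. Choice of $e$.} Fix coordinates for $y$. There is a finite set $T''\supset T'$ such that, for $v\notin T''$ and every non-zero $e\in\OO_v$, some integral point $x'\in V_{y,e}(k_v)$ satisfies $\iota_p(x')\in\cU(\OO_v)$. To see this, we may assume that $y$ is primitive at $v$ and that $\nabla G(y)\cdot p$ is a unit.

Suppose that $e$ is a unit. By Lemma \ref{basic}(2), the reduction of $V_{y,e}$ has $(1+o(1))N_v^{m-3}$ smooth points. Only $O(N_v^{m-4})$ of them are sent into $Z$ by $\iota_{\bar p}$, because $\dim Z'\leq m-4$. Any other smooth point lifts as required.

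Suppose that $e$ is not a unit. Choose $t\in\OO_v$ with $u_v+\bar t\bar p\in\Pi_{\bar y}$. The system
\[
f(x')=0,\qquad P_{x'}(p)=e,\qquad \nabla f(x')\cdot p=te,\qquad P_{x'}(y)=0
\]
has $u_v+\bar t\bar p$ as a solution modulo $v$. This solution is non-singular, by (b) and because the lines of $R_p$ are transversal to $\Pi_y$. It lifts to a solution $x'$, and $\iota_p(x')=x'-tp$ reduces to $u_v$.

Now, for each finite $v\in T''$, Step 2 gives $x'_v\in(V_y\setminus\Pi_p)(k_v)$ with $\iota_p(x'_v)\in W_v$. We may assume that the function $P_x(p)$ on $V_y$ is smooth at $x'_v$. Choose $e\in k^\times$ integral outside $T''$ and close to $P_{x'_v}(p)$ at these places. There are infinitely many such $e$. So we may also require that the pair defining $V_{y,e}$ is regular (Lemma \ref{slices}) and that $\dim(Z'\cap V_{y,e})\leq m-5$.

\emph{Step 4.} The involution $\iota_p$ restricts to a morphism $V_{y,e}\setminus Z'\to U$. By Step 3, the inverse image of $W$ is a non-empty open subset of $(V_{y,e}\setminus Z')(\A_k^{\infty_k})$. The set $Z'\cap V_{y,e}$ has codimension at least $2$ in $V_{y,e}$. The quadratic form of $V_{y,e}$ has $m-3\geq3$ variables and is isotropic at $v_0$. By Proposition \ref{fibre}, the inverse image of $W$ contains a $k$-point. Its image under $\iota_p$ lies in $U(k)\cap W$.
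\end{proof}

\section{Examples}

\begin{ex}
Let $m\geq6$ and $a_1,\dots,a_m,b\in k^\times$, and suppose that $\sum a_ix_i^3$ has a non-trivial zero over $k$. Then
\[
a_1x_1^3+\dots+a_mx_m^3=b
\]
satisfies arithmetic purity off a finite set of places. Here $\Sigma_2\cap X$ is the curve of points with at most two non-zero coordinates, so the involutions of \S\ref{secsix} are used to reach the local points near it.
\end{ex}

\begin{ex}\label{generic}
Let $G$ be a non-singular cubic form in five variables with a non-trivial zero over $k$. Let $f=G+g$, with $g$ a general polynomial of degree at most $2$. Then $\Xb$ is smooth.

For fixed $x$, the map sending $g$ to the value and the Hessian matrix of $f$ at $x$ is affine linear and surjective. Symmetric $5\times5$ matrices of rank at most $2$ have codimension $6$. So the pairs $(g,x)$ with $x\in\Sigma_2\cap X$ have codimension $7>5$, and $\Sigma_2\cap X$ is empty for general $g$. Thus Theorem \ref{main} applies.
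\end{ex}

\begin{ex}
Let $X$ and $S$ be as in Theorem \ref{main}. Let $g_1,g_2\in\OO_k[x_1,\dots,x_m]$ have a common zero locus of codimension $2$ in $X$. Suppose that for every $v\notin S$ the equation $f=0$ has a solution in $\OO_v^m$ at which $g_1$ or $g_2$ is a unit. Then $f=0$ has a solution $x$ in $S$-integers such that $g_1(x)$ and $g_2(x)$ generate the unit ideal of the ring of $S$-integers.
\end{ex}

\begin{rem}
For $m=4$, the level sets of $q_y$ are affine conics. These are torsors under tori and do not satisfy strong approximation, so Proposition \ref{fibre} is not available. In particular, our results say nothing about sums of four cubes.
\end{rem}

\end{document}
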